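\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The eighth moment at the central point]{An asymptotic formula for the eighth moment of $\Gamma_1(q)$-automorphic $L$-functions at the central point}
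\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured asymptotic formula for the eighth moment of central values of $L$-functions of cusp forms on $\Gamma_1(q)$, for almost all primes $q$. The result is unconditional, has no average over the critical line, and gives the first ten coefficients of the conjectured polynomial. For every prime $q$ we obtain the upper bound $(\log q)^{16}$. Previously, Chandee and Li \cite{CL} had proved the upper bound $q^\epsilon$.
\end{abstract}
\maketitle

\section{Introduction}

The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict that the $2\ell$-th moment of a unitary family of $L$-functions is a polynomial of degree $\ell^2$ in the logarithm of the conductor. For Dirichlet $L$-functions averaged over the modulus, the leading term has been confirmed for $\ell=3$ by Conrey, Iwaniec and Soundararajan \cite{CIS} and for $\ell=4$ by Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR8}. Both results include an integral along the critical line. This integral was removed from the sixth moment in \cite{CLMR6}, and its removal from the eighth moment is singled out in \cite{CLMR8} as a challenge.

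We consider the family of holomorphic cusp forms on $\Gamma_1(q)$. Using the large sieve of Iwaniec and Xiaoqing Li \cite{IL}, Djankovi\'c \cite{Dj} bounded its sixth moment by $q^\epsilon$. Chandee and Li \cite{CL6} found an asymptotic formula for the sixth moment, again integrated along the critical line, and Stucky \cite{St} obtained the bound $(\log q)^9$ at the central point. For the eighth moment, the best result that we know in the literature is the bound $q^\epsilon$ of Chandee and Li \cite{CL}.

Two difficulties stand between that bound and an asymptotic formula. The eighth moment is a bilinear sum over $mn\le q^4$. When $m$ and $n$ are both near $q^2$, the large sieve only just suffices, and no powers of $\log q$ may be lost. At the central point one also meets unbalanced sums, with $m$ as large as $q^4$, and these are beyond the reach of the large sieve.

We now fix notation. Let $k\ge3$ be odd and let $q$ be prime. For an odd character $\chi$ modulo $q$, let $\mathcal H_\chi$ be the basis of normalized newforms of $S_k(\Gamma_0(q),\chi)$. For $f\in\mathcal H_\chi$ we write $L(f,s)=\sum\lambda_f(n)n^{-s}$, where
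\begin{equation}\label{hecke}
\lambda_f(m)\lambda_f(n)=\sum_{d|(m,n)}\chi(d)\lambda_f(mn/d^2).
\end{equation}
Put $\hat q=\sqrt q/2\pi$, $\gamma(z)=\hat q^{\,z}\Gamma(\frac k2+z)/\Gamma(\frac k2)$ and $\Lambda_f(z)=\gamma(z)L(f,\frac12+z)$. Then, with $\mathfrak g(\chi)$ the Gauss sum,
\begin{equation}\label{fe}
\Lambda_f(z)=\omega_f\Lambda_{\bar f}(-z),\qquad |\omega_f|=1,\qquad \overline{\omega}_f^{\,2}=-\mathfrak g(\bar\chi)^2\lambda_f(q)^2/q;
\end{equation}
see \cite[Chapter 14]{IK}. The harmonic average over the family is
\[
\E\,\alpha_f=\frac2{\phi(q)}\sum_{\substack{\chi\bmod q\\\chi(-1)=-1}}\ \sumh_{f\in\mathcal H_\chi}\alpha_f,\qquad
\sumh_{f\in\mathcal H_\chi}\alpha_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in\mathcal H_\chi}\frac{\alpha_f}{\|f\|^2}.
\]
The Petersson norm is taken on $\Gamma_0(q)\backslash\mathbb H$, so that $\E\,1\sim1$. The eighth moment is
\[
M_4(q)=\E\,|L(f,1/2)|^8 .
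\]

\begin{thm}[Chandee and Li]
For fixed odd $k\ge3$ and any $\epsilon>0$, the bound $M_4(q)\ll_\epsilon q^\epsilon$ holds for all primes $q$.
\end{thm}

Let $P$ be the polynomial of degree $16$ predicted by the recipe of \cite{CFKRS}. It is defined in Lemma \ref{lem:R}, and its leading coefficient is $24024\,\mathfrak a/16!$, where
\[
\mathfrak a=\prod_p\Big(1-\frac1p\Big)^{16}\int_{U(2)}|\det(1-p^{-1/2}U)|^{-8}\,dU .
\]

\begin{thm}\label{main}
Let $k\ge3$ be odd, $Q\ge3$ and $D\ge1$. Then
\[
M_4(q)=P(\log q)+O\big(D^{10}(\log q)^6\big)
\]
for all but $O(Qe^{-D})$ primes $Q<q\le2Q$. The implied constants depend only on $k$.
\end{thm}

The choices $D=2\log\log Q$, $D=\delta\log Q$ and $D=2\log Q$ give the following.

\begin{cor}
\textup{(i)} For $q$ in a set of primes of relative density one,
\[
M_4(q)=P(\log q)+O\big((\log q)^6(\log\log q)^{10}\big)\sim24024\,\mathfrak a\,\frac{(\log q)^{16}}{16!}.
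\]
\textup{(ii)} For each $\epsilon>0$ there is $\delta>0$ such that $|M_4(q)/P(\log q)-1|\le\epsilon$ for all but $O_\epsilon(Q^{1-\delta})$ primes $q\le Q$.

\noindent\textup{(iii)} For every prime $q$ we have $M_4(q)\ll(\log q)^{16}$.
\end{cor}

One expects the asymptotic formula to hold for every prime, with a power saving. We prove neither of these. The exceptional set comes only from the unbalanced sums.

Our proof writes each of the eight $L$-values as an integral of smooth sums over their length. When the eight lengths are not all close together, we get a saving on average over $q$. For $m\le q^3$ this comes from the variation of an archimedean phase with $q$. For $m>q^3$ we apply the functional equation to two more factors and use Kloosterman fractions. It follows that the error term varies slowly with the differences of the shifts. We can therefore recover it from its values at well separated shifts, where the whole moment is much smaller than $(\log q)^{16}$.

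Several ingredients come from earlier work. The lowering of the modulus in Section \ref{sec:first}, and the use of Weber's integral with Poisson summation in Section \ref{sec:polar}, go back to \cite{IL} and \cite{CL6}. Bounding the dual terms by a hybrid eighth moment of Dirichlet $L$-functions follows \cite{CLMR8}. Dualizing only some of the variables in an unbalanced sum is in the spirit of \cite{CLMR6}.

\section{Shifted moments and initial setup}

Throughout, $Q$ is large, $\LL=\log Q$, and $q$ is a prime in $(Q,2Q]$. The letters $B$ and $\delta$ denote a large and a small positive constant, which may change from line to line. We write $\sigma(n)$ for the number of divisors, $\widetilde V$ for the Mellin transform, and $n\sim N$ for $N\le n<2N$.

For $\alpha\in\mathbb C^r$, let $\cC_\alpha(d,m)$ be the multiplicative function whose value at $(p^a,p^b)$ is the Schur polynomial $s_{(a+b,a)}(p^{-\alpha_1},\dots,p^{-\alpha_r})$. Cauchy's identity \cite[I.4]{Mac} gives
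\begin{equation}\label{cauchy}
\prod_{i}L(f,s+\alpha_i)=\sum_{d,m\ge1}\frac{\cC_\alpha(d,m)\chi(d)\lambda_f(m)}{(d^2m)^s},
\end{equation}
and Weyl's dimension formula gives
\begin{equation}\label{Cbound}
|\cC_\alpha(d,m)|\le\sigma(dm)^B(d^2m)^{-\min\re\alpha_i}.
\end{equation}
For $\alpha,\beta\in\mathbb C^4$ put
\[
\cZ(\alpha;\beta)=\sum_{d,m}\frac{\cC_\alpha(d,m)\cC_\beta(d,m)}{d^2m}=\mathcal A(\alpha;\beta)\prod_{i,j}\zeta(1+\alpha_i+\beta_j).
\]
The Euler factors of $\cZ$ and of the product of zeta functions differ only through partitions with at least three rows. Hence $\mathcal A$ is holomorphic and bounded when all real parts are at least $-1/4$. By orthogonality of the characters of $U(2)$, $\mathcal A(0;0)=\mathfrak a$.

For $\bz\in\mathbb C^8$, the shifted moment and its predicted value are
\begin{gather*}
\cM(\bz)=\E\,\overline\omega_f^{\,4}\prod_{i=1}^8\Lambda_f(z_i)=\E\prod_{i\le4}\Lambda_f(z_i)\prod_{j\ge5}\Lambda_{\bar f}(-z_j),\\
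\cR(\bz)=\sum_S\prod_{i\in S}\gamma(z_i)\prod_{j\notin S}\gamma(-z_j)\ \cZ\big((z_i)_{i\in S};(-z_j)_{j\notin S}\big),
\end{gather*}
where $S$ runs over the four-element subsets of $\{1,\dots,8\}$. Set $\cE=\cM-\cR$. All three functions are symmetric and invariant under $\bz\mapsto-\bz$; for $\cM$ this uses $f\mapsto\bar f$. Note that $\cM(0)=M_4(q)$.

\begin{lem}\label{lem:R}
The function $\cR$ is holomorphic for $|\re z_i|<1/4$. For $|\re z_i|\le1/10$,
\[
\cR(\bz)\ll e^{-\sum|\im z_i|}\sum_S\hat q^{\,\re(\sum_{i\in S}z_i-\sum_{j\notin S}z_j)}\prod_{i\in S,\,j\notin S}\min\big(\LL,|z_i-z_j|^{-1}\big).
\]
Moreover $\cR(0)=P(\log q)$, where $P$ is a polynomial of degree $16$ that depends only on $k$ and has leading coefficient $24024\,\mathfrak a/16!$.
\end{lem}

\begin{proof}
The product $\cR(\bz)\prod_{i<j}(z_i-z_j)$ is holomorphic and antisymmetric, so $\cR$ is holomorphic. Choose $r\in[1,100]$ at distance at least $1$ from each of the $28$ numbers $\LL|z_i-z_j|/|i-j|$. Then $\cR(\bz)$ is the mean of $\cR(\bz')$ over $\bz'=\bz+\xi(1,2,\dots,8)$ with $|\xi|=r/\LL$. On this circle $|z_i'-z_j'|\gg\LL^{-1}+|z_i-z_j|$, so the bound follows term by term from Stirling's formula.

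The value $\cR(0)$ is the constant term of the Laurent expansion at $\xi=0$ when $\bz=0$. Each summand has a pole of order $16$ there and depends on $q$ only through a power of $\hat q$. This gives a polynomial in $\log q$ with leading coefficient
\[
\mathfrak a\lim_{\bz\to0}\sum_S\exp\Big(\tfrac12\sum_{i\in S}z_i-\tfrac12\sum_{j\notin S}z_j\Big)\prod_{i\in S,\,j\notin S}(z_i-z_j)^{-1}.
\]
The limit is the unitary constant $24024/16!$; see \cite[Section 2]{CFKRS}.
\end{proof}

For $F\in\{\cM,\cR,\cE\}$ we use the full and partial Fourier transforms
\begin{gather*}
\widehat F(\bu)=\frac1{(2\pi i)^8}\int_{(i\mathbb R)^8}F(\bz)e^{\bu\cdot\bz}\,d\bz\qquad(\bu\in\mathbb R^8),\\
F(\alpha,\beta;x,y)=\frac1{(2\pi i)^2}\int_{(0)}\int_{(0)}F(\alpha+s_1,-\beta-s_2)e^{s_1x+s_2y}\,ds_1\,ds_2 .
\end{gather*}
Thus $\widehat\cM(\bu)=\E\,\overline\omega_f^{\,4}\prod_i\Theta_f(u_i)$, where
\[
\Theta_f(u)=\sum_n\frac{\lambda_f(n)}{\sqrt n}\,w\Big(\frac n{\hat qe^u}\Big)=\omega_f\overline{\Theta_f(-u)},\qquad w(\xi)=\frac{\xi^{k/2}e^{-\xi}}{\Gamma(k/2)} .
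\]
By Deligne's bound,
\begin{equation}\label{theta}
\Theta_f(u)\ll Q\exp\big(-e^{|u|}/2\hat q\big).
\end{equation}
Let $\|\bu\|=\max|u_i|$. We move all the contours in $\widehat\cR$, or just one of them, by $\pm1/10$. Lemma \ref{lem:R} and \eqref{theta} then give
\begin{equation}\label{tails}
\widehat\cR(\bu)\ll\LL^{16}e^{-|u_1+\dots+u_8|/10},\qquad
\widehat\cE(\bu)\ll\LL^{16}e^{-\|\bu\|/20}\ \text{ if }\|\bu\|\ge\LL .
\end{equation}

Theorem \ref{main} will follow from two propositions. In the first, the two sums have lengths about $Q^2e^x$ and $Q^2e^y$.

\begin{prop}\label{prop:A}
Let $1/\LL\le\eta\le1$ and $|x|,|y|\le4\LL$. Let the entries of $\alpha,\beta\in\mathbb C^4$ have real parts in $[-3/\LL,3/\LL]$. Suppose that the numbers $|\alpha_i-\alpha_j|$, $|\beta_i-\beta_j|$ with $i\ne j$ are all at least $\eta$, and let $\Delta$ be the largest of them.

\textup{(a)} If $x,y\le0$, then for every $q$,
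\[
\cE(\alpha,\beta;x,y)\ll\eta^{-B}e^{-\delta\Delta}\LL^{11/2}e^{\delta\max(x,y)}.
\]

\textup{(b)} If $y\le x$ and $x+y\le0$, then
\[
\frac1Q\sum_q|\cE(\alpha,\beta;x,y)|\ll e^{-\delta\Delta}\LL^B\big(e^{\delta(x+y)}+e^{(x-\LL)/2}\big).
\]
\end{prop}

\begin{prop}\label{prop:B}
Let $1\le M,N\le Q^{10}$ and fix $A\ge0$. Let $a(d,m)$ and $b(d,m)$ be independent of $q$, bounded by $\sigma(dm)^A/(d\sqrt m)$, and supported on $d^2m\sim M$ and $d^2m\sim N$ respectively. Then
\begin{multline*}
\frac1Q\sum_q\Big|\E\,\overline\omega_f^{\,2}\sum_{\substack{d_1,m\\q\nmid m}}a(d_1,m)\overline{\chi(d_1)\lambda_f(m)}\sum_{d_2,n}b(d_2,n)\chi(d_2)\lambda_f(n)\Big|\\
\ll\LL^B\Big(\frac{M^{3/2}N^{1/2}+MN}{Q^3}+\frac{M+N}{Q^2}\Big)^{1/2}.
\end{multline*}
\end{prop}

\section{Deduction of Theorem \ref{main}}

For $\bu\in\mathbb R^8$ put
\[
x(\bu)=u_1+\dots+u_4,\quad y(\bu)=-(u_5+\dots+u_8),\quad\spr\bu=\max u_i-\min u_i .
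\]
If $u_1\le\dots\le u_8$, then
\begin{equation}\label{order}
x(\bu)+y(\bu)\le-\spr\bu .
\end{equation}
In the definition of $\widehat\cE$, substitute $\bz=(\alpha+s_1,-\beta-s_2)$ with $\alpha_4=\beta_4=0$, and move to $\re\alpha_j=\re\beta_j=j/\LL$ for $j\le3$. We apply Proposition \ref{prop:A} with $\eta=1/\LL$, $x=x(\bu)$, $y=y(\bu)$, and integrate over $\alpha$ and $\beta$. For $\|\bu\|\le\LL$ this gives
\begin{align}
\widehat\cE(\bu)&\ll\LL^Be^{\delta\max(x,y)}&&\text{if }x,y\le0,\label{Ea}\\
\frac1Q\sum_q|\widehat\cE(\bu)|&\ll\LL^B\big(e^{\delta(x+y)}+e^{(x-\LL)/2}\big)&&\text{if }y\le x,\ x+y\le0.\label{Eb}
\end{align}
Taking $\bu=(u,u,u,u,-u,-u,-u,-u)$ with $u\le0$ in \eqref{Ea} and \eqref{tails}, we find that
\begin{equation}\label{theta8}
\E\,|\Theta_f(u)|^8\ll\LL^B\qquad\text{for all real }u.
\end{equation}

Let $\bv=(-3,-1,1,3)$ and $\ell(\bu)=(\bv,\bv)\cdot\bu$, so that $|\ell(\bu)|\le8\spr\bu$. For real $\tau$ define
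\[
E(\tau)=\cE(i\tau\bv,i\tau\bv)=\int_{\mathbb R^8}\widehat\cE(\bu)e^{-i\tau\ell(\bu)}\,d\bu .
\]
Our aim is to bound $E(0)$.

\begin{lem}\label{lem:every}
For every $q$ and every $\tau\ne0$ we have $E(\tau)\ll\LL^6(1+|\tau|^{-10})$.
\end{lem}

\begin{proof}
Put $\alpha=i\tau\bv$ and $h=\min(1,|\tau|+1/\LL)$. We first show that for imaginary $s_1,s_2$,
\begin{equation}\label{Rsep}
\cR(\alpha+s_1,\alpha-s_2)\ll\frac{\LL^5h^{-11}e^{-|s_1|-|s_2|}}{1+\LL|s_1+s_2|}.
\end{equation}
Fix $S$ in Lemma \ref{lem:R}. Since $z_1-z_5=s_1+s_2$, one of the sixteen pairs $i\in S$, $j\notin S$ has $|z_i-z_j|\ge|s_1+s_2|/2$. Each $z_i$ is at distance less than $|\tau|$ from at most one other coordinate. So at most four of the other fifteen factors need be bounded by $\LL$, and the rest are $O(1/h)$. This proves \eqref{Rsep}.

As $\LL^5h^{-11}\le\LL^6h^{-10}$, it remains to prove $\cM(\alpha,\alpha)\ll\LL^6h^{-10}$. Let
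\[
\mathcal F(x)=\frac1{2\pi i}\int_{(0)}\prod_{j\le4}\Lambda_f(\alpha_j+s)e^{sx}\,ds .
\]
Then $\E\,\mathcal F(x)\overline{\mathcal F(y)}=\cM(\alpha,-\alpha;x,y)$. Also $\mathcal F(x)=\omega_f^4\overline{\mathcal F(-x)}$, so
\[
\cM(\alpha,\alpha)=\E\Big|\int_{\mathbb R}\mathcal F(x)\,dx\Big|^2\le4\,\E\Big|\int_{-\infty}^0\mathcal F(x)\,dx\Big|^2 .
\]
The range $x<-4\LL$ is negligible, since $\mathcal F(x)\ll Q^2e^x$. Let $x_0=B_0\log\LL$ with $B_0$ a large constant. We will use the formula
\begin{equation}\label{slice}
\cE(\alpha,-\alpha;x,y)=\int_{x(\bu)=x,\ y(\bu)=y}\widehat\cE(\bu)e^{-i\tau\ell(\bu)}\,du_1du_2du_3du_5du_6du_7 .
\end{equation}

\emph{The range $-4\LL\le x\le-x_0$.} For $x,y$ in this range, \eqref{Ea} and \eqref{tails} show that \eqref{slice} is $O(\LL^{-2})$. We integrate $\cR(\alpha,-\alpha;x,y)$ over $x$ and $y$ first and then use \eqref{Rsep}. The contribution of the range is
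\[
\ll1+\LL^5h^{-11}\iint_{\mathbb R^2}\frac{d\xi_1\,d\xi_2}{(1+|\xi_1|)(1+|\xi_2|)(1+|\xi_1+\xi_2|)}\ll\LL^5h^{-11}.
\]

\emph{The range $-x_0\le x\le0$.} Denote \eqref{slice} with $y=x$ by $\psi(\tau)$. On its domain of integration $u_1+\dots+u_8=0$. After ordering the coordinates we therefore have $x(\bu)=y(\bu)\le-\frac12\spr\bu$, by \eqref{order}. Hence \eqref{Ea} and \eqref{tails} give $\widehat\cE(\bu)\ll\LL^Be^{-\delta\|\bu\|}$ there. It follows that $\psi^{(J)}\ll_J\LL^B$ for every $J$, with $B$ independent of $J$.

Let $\eta=\LL^{-\epsilon}$, and let $\pm$ be the sign of $\tau$. Taking a $J$-th difference,
\[
\psi(\tau)\ll_J\max_{1\le j\le J}|\psi(\tau\pm j\eta)|+\eta^J\LL^B .
\]
Proposition \ref{prop:A}(a) bounds the maximum by $\LL^{11/2+B\epsilon}$. Fixing $\epsilon$ small and then $J$ large, we get $\psi(\tau)\ll\LL^{23/4}$. Together with \eqref{Rsep}, this gives
\[
\E|\mathcal F(x)|^2\ll\LL^{23/4}+\LL^4h^{-11}\log\LL .
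\]
By Cauchy--Schwarz the range contributes at most $x_0^2$ times this, which is $O(\LL^6h^{-10})$.
\end{proof}

\begin{lem}\label{lem:average}
For $H\ge1$ we have $\displaystyle\frac1Q\sum_q\int_{\spr\bu>H}|\widehat\cE(\bu)|\,d\bu\ll\LL^Be^{-\delta H}$.
\end{lem}

\begin{proof}
By \eqref{tails} we may restrict to $\|\bu\|\le\LL$, so that $H<s:=\spr\bu\le2\LL$. By symmetry we may assume $u_1\le\dots\le u_8$ and $\sum u_i\ge0$. Then $y\le x$ and $x+y\le-s$.

\emph{Case 1: $x\le\LL-s/10$.} The required bound is immediate from \eqref{Eb}.

\emph{Case 2: $x>\LL-s/10$.} Now $x>0$ and $y\le-\LL-9s/10$, so $\widehat\cR(\bu)\ll\LL^{16}e^{-\delta s}$ by \eqref{tails}. In $\widehat\cM$ we may assume $u_8\le\LL/2+2\log\LL$, by \eqref{theta}. The functional equation gives
\[
\overline{\widehat\cM(\bu)}=\E\,\overline\omega_f^{\,2}\,\overline{\Theta_f(u_1)\Theta_f(u_2)}\prod_{j\ge3}\Theta_f(-u_j).
\]
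These sums have lengths $N_j=\hat qe^{u_j}$ for $j\le2$ and $N_j=\hat qe^{-u_j}$ for $j\ge3$. Put $M=N_1N_2$ and $N=N_3\cdots N_8$. Since $u_3+u_4\ge\max(0,u_1+u_2)$, we have
\begin{gather*}
\frac{M^3N}{Q^6}\asymp e^{3(u_1+u_2)-(u_3+\dots+u_8)}\le e^{-s},\qquad\frac M{Q^2}\ll e^{2u_8-s-\LL}\le\LL^4e^{-s},\\
\frac{MN}{Q^3}+\frac N{Q^2}\ll e^{\LL+y}\le e^{-9s/10}.
\end{gather*}
The terms with $q\mid n$ in $\Theta_f(u_1)$ and $\Theta_f(u_2)$ total $O(Q^{-1/2}\LL^2)$. By H\"older's inequality and \eqref{theta8}, we may delete them at a cost of $O(Q^{-1/3})$.

Now take the $\log N_j$ as variables of integration. For all $q$ they lie in a single set of volume $O(\LL^8)$, on which the four ratios above are $O(\LL^4e^{-9H/10})$. Fix the $N_j$ and multiply out using \eqref{hecke}. The first two sums and the last six give coefficients independent of $q$. These are
\[
\ll\sigma(dm)^B(d^2m)^{-1/2}\min(1,M/d^2m)^{100},
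\]
and the same with $N$ in place of $M$. We split them into dyadic ranges. Those beyond $Q^{10}$ are trivially negligible, and Proposition \ref{prop:B} bounds the others by $\LL^Be^{-\delta H}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are $O(Q/\LL)$ primes in $(Q,2Q]$, so we may assume $D\ge\log\LL$. Let $H=B_1D$ with $B_1$ a large constant. By Lemma \ref{lem:average}, $\int_{\spr\bu>H}|\widehat\cE|\le1$ for all but $O(Qe^{-D})$ primes $q$.

Fix $\Phi_0\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-8,8]$, and put $\Phi(\xi)=(\xi^{10}\Phi_0(\xi))^{(10)}/10!$. Then $\Phi=1$ on $[-8,8]$, and $\Phi(\xi)=\int\tau^{10}\Psi(\tau)e^{-i\tau\xi}d\tau$ for a Schwartz function $\Psi$. For the remaining primes,
\[
E(0)=\int\widehat\cE(\bu)\Phi\Big(\frac{\ell(\bu)}H\Big)d\bu+O(1)=\int E\Big(\frac\tau H\Big)\tau^{10}\Psi(\tau)\,d\tau+O(1).
\]
This is $O(H^{10}\LL^6)$ by Lemma \ref{lem:every}.
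\end{proof}

\section{Preliminary lemmas}

We begin with Petersson's formula \cite[Proposition 14.5]{IK}.

\begin{lem}\label{lem:pet}
For $m,n\ge1$,
\[
\sumh_{f\in\mathcal H_\chi}\lambda_f(m)\overline{\lambda_f(n)}=1_{m=n}+2\pi i^{-k}\sum_{q|c}\frac1c\sumstar_{x\bmod c}\chi(x)e\Big(\frac{nx+m\bar x}c\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\]
\end{lem}

The next lemma separates variables in the Bessel function. For $Z>0$ we always write
\[
Z_1=1+Z,\qquad\kappa=Z/Z_1 .
\]

\begin{lem}\label{lem:bessel}
There is a function $\varrho(\xi)\ll\kappa^2Z_1^{-1}(1+|\xi|/Z_1)^{-4}$ such that
\[
J_{k-1}(4\pi Zv)=\int_{\mathbb R}\varrho(\xi)v^{2i\xi}\,d\xi\qquad(1/16\le v\le16).
\]
\end{lem}

\begin{proof}
Take $\varrho(\xi)=\pi^{-1}\int W_0(v)J_{k-1}(4\pi Zv)v^{-1-2i\xi}dv$ with a fixed smooth cutoff $W_0$. If $Z\le1$, all derivatives of $J_{k-1}(4\pi Zv)$ are $O(Z^2)$, and we integrate by parts. If $Z>1$, write $J_{k-1}(x)=\re(e^{ix}W_1(x))$ with $W_1^{(j)}(x)\ll x^{-1/2-j}$. The second derivative test gives $O(1/Z)$ when $|\xi|\asymp Z$. Otherwise integration by parts gives $O((Z+|\xi|)^{-5})$.
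\end{proof}

It is convenient to measure sums in a dual Sobolev norm. For a complex measure $\nu$ supported on $[1/2,2]$ and $Y\ge1$, put
\[
\|\nu\|_Y=\sup\Big\{\Big|\int\varphi\,d\nu\Big|:\ \varphi\text{ smooth},\ \sum_{j=0}^2Y^{-j}\|\varphi^{(j)}\|_{L^2[1/4,4]}\le1\Big\}.
\]
This increases with $Y$. If $\psi^{(j)}\ll Y^j$ for $j\le2$, then $\|\psi\nu\|_Y\ll\|\nu\|_Y$.

\begin{lem}\label{lem:norm}
\textup{(a)} We have
\[
\|\nu\|_Y^2\asymp\int_{\mathbb R}\Big|\int e(\xi x)\,d\nu\Big|^2\frac{d\xi}{(1+|\xi|/Y)^4}\asymp\int_{\mathbb R}\Big|\int x^{i\xi}\,d\nu\Big|^2\frac{d\xi}{(1+|\xi|/Y)^4}.
\]
\textup{(b)} For $U>0$,
\[
\frac1Q\sum_q\|e(\pm UQx/q)\,\nu\|_Y^2\ll\Big(\frac1Q+\frac Y{Y+U}\Big)\|\nu\|_{Y+U}^2 .
\]
\textup{(c)} Let $\nu_\theta$ have mass $b_ne(n\theta)$ at $n/N$ for $N/2\le n\le2N$. Then
\[
\sum_{c\le C}\ \sumstar_{a\bmod c}\|\nu_{a/c}\|_Y^2\ll(C^2Y+N)\sum|b_n|^2 .
\]
\end{lem}

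\begin{proof}
(a) After multiplying $\varphi$ by a fixed cutoff, we may take the $L^2$ norms over $\mathbb R$. The first estimate is then Plancherel's theorem and duality. The second is the same argument in the variable $\log x$.

(b) The points $UQ/q$ lie in $[U/2,U]$ and are spaced by $\gg U/Q$. Hence
\[
\sum_q\Big(1+\frac{|\xi\mp UQ/q|}Y\Big)^{-4}\ll\Big(1+\frac{QY}{Y+U}\Big)\Big(1+\frac{|\xi|}{Y+U}\Big)^{-4},
\]
and we apply (a).

(c) By (a), the left side is
\[
\ll N\int_0^1\Big|\sum b_ne(n\theta)\Big|^2\sum_{a/c}\Big(1+\frac{N|\theta-a/c|}Y\Big)^{-4}d\theta,
\]
where $a/c$ runs over all rationals with denominator at most $C$. The inner sum is $O(1+C^2Y/N)$.
\end{proof}

For $\alpha,\beta$ as in Proposition \ref{prop:A}, put $\Xi=2+\eta^{-1}+\max|\alpha_i|+\max|\beta_j|$. The following is a shifted form of \cite[Proposition 3.2]{CLMR8}.

\begin{lem}\label{lem:dir}
For $T,Y\ge1$,
\[
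\sum_{c\le T}\frac c{\phi(c)}\sumstar_{\psi\bmod c}\int_{-Y}^Y\prod_{j\le4}|L(\tfrac12+i\xi+\alpha_j,\psi)|^2d\xi\ll\Xi^B\LL^4(TY)^{2+B/\LL}.
\]
\end{lem}

\begin{proof}
We may restrict to $c\asymp T$ and $1+|\xi|\asymp Y$. Put $X=(TY)^2$. The approximate functional equation \cite[Theorem 5.3]{IK} writes the product of the four $L$-functions as a sum of three terms. The first is
\[
\frac1{2\pi i}\int_{(1)}\sum_n\frac{\cC_\alpha(1,n)\psi(n)}{n^{1/2+i\xi+s}}\,\mathcal G(s)\frac{ds}s .
\]
The second is $O((\Xi X)^{B/\LL})$ times the same expression for $(-\alpha,\bar\psi,-\xi)$. The third is a polar term $O(\Xi^B)$, present only for $c=1$. Here $\mathcal G(s)$ is $c^{2s}e^{s^2}$ times a ratio of gamma factors. It satisfies $\mathcal G(0)=1$ and $\mathcal G(s)\ll\Xi^BX^{\re s}e^{-|s|}$ for $-1/4\le\re s\le1$.

For the terms $n\le X$, move to $\re s=-1/4$. After Cauchy--Schwarz in $s$, we are left with Dirichlet series whose coefficients are independent of $\psi$ and $\xi$ and satisfy $|a_n|\le|\cC_{\pm\alpha}(1,n)|n^{-1/2}\min(1,X/n)$. Gallagher's hybrid large sieve (\cite{Ga}, \cite[Lemma 3.1]{CLMR8}) bounds their mean square by
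\begin{align*}
\sum_n(T^2Y+n)|a_n|^2&\ll X^{1+10/\LL}\sum_n\frac{|\cC_{\pm\alpha}(1,n)|^2}{n^{1+10/\LL}}\\
&\ll X^{1+10/\LL}\prod_{i,j}\Big|\zeta\Big(1+\frac{10}\LL\pm(\alpha_i+\bar\alpha_j)\Big)\Big| .
\end{align*}
The four factors with $i=j$ are $O(\LL)$, and the others are $O(\Xi)$.
\end{proof}

Finally, we need a mean square estimate for Kloosterman fractions.

\begin{lem}\label{lem:frac}
Let $|\theta_q|\le1$, let $1\le C,M\le Q^{200}$, and fix $A\ge0$. Then
\[
\sum_{m\le M}\sigma(m)^A\sum_{c\le C}\Big|\sum_{q\nmid m}\theta_q\,e\Big(\frac{c\bar m}q\Big)\Big|^2\ll\LL^BQ(CM+QC+QM).
\]
\end{lem}

\begin{proof}
Majorize the sum over $c$ by a weight with compactly supported Fourier transform, and apply Poisson summation. The left side is $\ll C\sum\sigma(m)^A$, summed over the triples $(m,q_1,q_2)$ for which $\bar m(q_2-q_1)/q_1q_2$ is within $1/C$ of an integer. The terms $q_1=q_2$ give $O(CMQ\LL^B)$.

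If $q_1\ne q_2$, then $jm=(1+lq_1)q_2-q_1\ne0$ for some $|j|\le4Q^2/C$ and $l\ll1+M/C$. These terms give at most
\[
C\sum_{l,q_1}\ \sum_{q_2\ne q_1}\sigma\big(|(1+lq_1)q_2-q_1|\big)^{A+1}.
\]
By Landreau's inequality \cite{La}, $\sigma(n)^{A+1}\ll\sum_{d|n,\,d\le Q}\sigma(d)^B$ for $n\le Q^{300}$. Since $(1+lq_1,q_1)=1$, each $d$ confines $q_2$ to at most one class modulo $d$. So the sum over $q_2$ is $O(Q\LL^B)$, and the total is $O((C+M)Q^2\LL^B)$.
\end{proof}

\section{First step toward the proof of Proposition \ref{prop:A}}\label{sec:first}

Adding an imaginary constant to all entries of $\alpha$, or of $\beta$, does not change $|\cE(\alpha,\beta;x,y)|$. So we assume $\im\alpha_4=\im\beta_4=0$, and then $\Xi\ll\eta^{-1}+\Delta$. For weights $V_1,V_2$ define
\begin{multline*}
\cS(V_1,V_2)=\E\sum_{d_1,m}\frac{\cC_\alpha(d_1,m)\chi(d_1)\lambda_f(m)}{d_1\sqrt m}V_1(d_1^2m)\\
\times\sum_{d_2,n}\frac{\cC_\beta(d_2,n)\overline{\chi(d_2)\lambda_f(n)}}{d_2\sqrt n}V_2(d_2^2n).
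\end{multline*}
Let $\cZ_{ij}(\alpha;\beta)$ be $\cZ(\alpha;\beta)$ with $\alpha_i$ replaced by $-\beta_j$ and $\beta_j$ by $-\alpha_i$. The expected main term is
\begin{gather*}
\cS_0(V_1,V_2)=\frac1{(2\pi i)^2}\int_{(\frac1{10})}\int_{(\frac1{10})}\widetilde V_1(s_1)\widetilde V_2(s_2)\,\mathcal Y(\alpha+s_1;\beta+s_2)\,ds_1\,ds_2,\\
\mathcal Y(\alpha;\beta)=\cZ(\alpha;\beta)+\sum_{i,j}\frac{\gamma(-\alpha_i)\gamma(-\beta_j)}{\gamma(\alpha_i)\gamma(\beta_j)}\cZ_{ij}(\alpha;\beta).
\end{gather*}
Fix a smooth $W$ supported on $[1/2,2]$ with $\sum_{j\in\mathbb Z}W(\xi/2^j)=1$ for $\xi>0$.

\begin{lem}\label{lem:block}
Let $Q^{-20}\le N\le M\le Q^{20}$. Let $V_1(\xi)=W(\xi/M)w_1(\xi)$ and $V_2(\xi)=W(\xi/N)w_2(\xi)$. Here $w_1,w_2$ may depend on $q$, and $\xi^jw_i^{(j)}(\xi)\ll_j1$ for $\xi\asymp M$ and $\xi\asymp N$ respectively. Then
\begin{align}
\cS-\cS_0&\ll\Xi^B\LL^{11/2}\Big(\frac{\sqrt M}Q+\frac M{Q^2}+Q^{-1/2}\Big),\label{block1}\\
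\frac1Q\sum_q|\cS-\cS_0|&\ll(\Xi\LL)^B\Big(\frac{(MN)^{1/4}}Q+\frac{\sqrt M}{Q^{3/2}}+Q^{-1/2}\Big)\Big(1+\frac{MN}{Q^4}\Big).\label{block2}
\end{align}
\end{lem}

We first check that this lemma implies Proposition \ref{prop:A}. Take
\[
\widetilde V_1(s)=e^{sx}\prod_i\gamma(\alpha_i+s),\qquad\widetilde V_2(s)=e^{sy}\prod_j\gamma(\beta_j+s).
\]
By \eqref{cauchy}, $\cM(\alpha,\beta;x,y)=\cS(V_1,V_2)$. In $\cR(\alpha,\beta;x,y)$ move both contours to real part $1/10$. The sets $S$ with $|S\cap\{1,2,3,4\}|\ge3$ give exactly $\cS_0(V_1,V_2)$. For the other sets the power of $\hat q$ is $O(1)$, so they give $O(\Xi^Be^{-\Delta/2}e^{(x+y)/10})$.

Let $M_0=Q^2e^x$ and $\Delta_\alpha=\max|\alpha_i-\alpha_j|$. Moving contours gives, for any $A$,
\[
\xi^jV_1^{(j)}(\xi)\ll_{j,A}e^{-\Delta_\alpha/2}\min\big(\xi/M_0,(M_0/\xi)^A\big),
\]
and likewise for $V_2$ with $N_0=Q^2e^y$. Insert the partition of unity. The pieces with $M$ or $N$ outside $[Q^{-20},Q^{20}]$ are negligible, by the trivial bound $\Xi^B(1+M)(1+N)$ for a normalized piece of $\cS$ or $\cS_0$. To the others we apply Lemma \ref{lem:block}, using $f\mapsto\bar f$ to exchange the two sums when $N>M$. The resulting sums are dominated by $M\asymp M_0$, $N\asymp N_0$. Since $x,y\ge-4\LL$, the terms $Q^{-1/2}$ are absorbed when $\delta$ is small. This gives Proposition \ref{prop:A}.

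We now begin the proof of Lemma \ref{lem:block}. For $t\ge1$ and $a\bmod t$, write $d=(a,t)$, $a=da'$, $t=dc$. Let $\nu_{a,t}$ be the measure on $(0,\infty)$ with mass
\[
\cC_\alpha(d,m)\,m^{-1/2}e(m\overline{a'}/c)\quad\text{at the point }d^2m\qquad(m\ge1).
\]
Define $\nu'_{a,t}$ in the same way with $\beta$. For any two such families of measures put
\[
\cO(\nu,\nu')=\sum_\pm\sum_{r,t\ge1}\ \sum_{a\bmod t}\iint V_1(x)V_2(y)\mathcal K_\pm(x,y;rtq)\,d\nu_{\mp(a+rq),t}(x)\,d\nu'_{\pm a,t}(y),
\]
where
\[
\mathcal K_\pm(x,y;X)=\frac{2\pi i^{\mp k}}X\,e\Big(\pm\frac{x+y}X\Big)J_{k-1}\Big(\frac{4\pi\sqrt{xy}}X\Big).
\]
The sum converges absolutely because $k\ge3$.

\begin{lem}\label{lem:formula}
We have
\[
\cS=\sum_{d,m}\frac{\cC_\alpha(d,m)\cC_\beta(d,m)}{d^2m}V_1(d^2m)V_2(d^2m)+\cO(\nu,\nu')+O(Q^{-1/2}).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:pet} and average over $\chi$. The diagonal has $m=n$ and $d_1\equiv\pm d_2\not\equiv0\pmod q$. It differs from the displayed sum only by terms with $\max(d_1,d_2)\ge q/2$ and $d_1\equiv\pm d_2\pmod q$, which total $O(Q^{-1/2})$.

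In the other terms replace $x$ by $\pm\bar x$. For $q\nmid d_1d_2$ they become
\begin{equation}\label{offdiag}
2\pi\sum_\pm i^{\mp k}\sum_{q|c}\frac1cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big)\sumstar_{\substack{x\bmod c\\d_1\equiv xd_2\ (q)}}e\Big(\pm\frac{mx+n\bar x}c\Big).
\end{equation}
Quadruples $(d_1,d_2,c,x)$ with $x\in(\mathbb Z/c)^*$ classify the $SL_2(\mathbb Z)$-orbits of pairs $(v_1,v_2)$ of integer vectors with positive determinant. Here $v_i=d_iv_i'$ with $v_i'$ primitive, $c=\det(v_1',v_2')$, and $v_2'\equiv xv_1'\pmod c$. The conditions in \eqref{offdiag} say that $v_1\equiv v_2\not\equiv0\pmod q$. We may add the pairs with $v_1\equiv v_2\equiv0$. Indeed $x$ is then unrestricted, both signs give $S(m,n;c)$, and $i^{-k}+i^k=0$.

Each orbit with $v_1\equiv v_2$ has a representative $v_1=(a+rq,t)$, $v_2=(a,t)$, where $r,t\ge1$ and $a\bmod t$ are unique. Then $c=rtq/d_1d_2$. Write $v_i'=(a_i,c_i)$ and $a_i\bar a_i-b_ic_i=1$. We may take $x=\bar a_1a_2-b_1c_2$ and $\bar x=\bar a_2a_1-b_2c_1$. Then $xc_1=c_2-\bar a_1c$ and $\bar xc_2=c_1+\bar a_2c$, that is,
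\[
\frac xc=-\frac{\bar a_1}{c_1}+\frac{d_1^2}{rtq},\qquad\frac{\bar x}c=\frac{\bar a_2}{c_2}+\frac{d_2^2}{rtq}.
\]
Substituting these in \eqref{offdiag} gives $\cO(\nu,\nu')$.
\end{proof}

The diagonal sum in Lemma \ref{lem:formula} is the part of $\cS_0$ that comes from $\cZ$. To find the rest, we separate the poles of
\[
G(s;a,t)=\int x^{1/2-s}\,d\nu_{a,t}(x)=d^{1-2s}\sum_m\frac{\cC_\alpha(d,m)}{m^s}e\Big(\frac{m\overline{a'}}c\Big).
\]
For a Dirichlet character $\psi$, comparing Euler products gives
\begin{equation}\label{K}
\sum_m\frac{\cC_\alpha(d,nm)\psi(m)}{m^s}=K_\alpha(d,n;s,\psi)\prod_iL(s+\alpha_i,\psi).
\end{equation}
Here $K_\alpha$ is a product over $p\mid dn$ and is multiplicative in $(d,n)$. With $a_0=\min\re\alpha_i$, it follows from \eqref{Cbound} that $K_\alpha$ is holomorphic and
\begin{equation}\label{Kbound}
K_\alpha(d,n;s,\psi)\ll(dn)^\epsilon(d^2n)^{-a_0}\qquad\text{for }\re s+a_0\ge1/4 .
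\end{equation}
Expand $e(m\overline{a'}/c)$ in characters $\psi$ modulo $c$. Let $\psi$ be induced by the primitive character $\psi^*$ modulo $c^*$, and write $c=c^*u$. The formula for imprimitive Gauss sums \cite[Lemma 3.1.3]{Mi} gives
\begin{equation}\label{Gchar}
\begin{split}
G(s;a,t)=\frac{d^{1-2s}}{\phi(c)}\sum_{\psi\bmod c}&\psi(a')\mathfrak g(\psi^*)\prod_iL(s+\alpha_i,\overline{\psi^*})\\
&\times\sum_{n|u}n^{1-s}\mu(u/n)\psi^*(u/n)K_\alpha(d,n;s,\overline{\psi^*}).
\end{split}
\end{equation}
So $G$ continues to $\re s\ge1/2$, with at most simple poles at $s=1-\alpha_i$. Only the principal character contributes to the residues $\rho_i(a,t)$, so they depend only on $t$ and the greatest common divisor $(a,t)$. Put
\[
\nu_{a,t}^\sharp=\sum_i\rho_i(a,t)x^{-1/2-\alpha_i}\,dx,\qquad\nu_{a,t}^\flat=\nu_{a,t}-\nu_{a,t}^\sharp .
\]
By Mellin inversion, for $\varphi\in C_c^\infty(0,\infty)$,
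\begin{equation}\label{flat}
\int\varphi\,d\nu^\flat_{a,t}=\frac1{2\pi}\int_{\mathbb R}G(\tfrac12+i\xi;a,t)\widetilde\varphi(i\xi)\,d\xi .
\end{equation}
Define $\rho_j'$, $\nu'^\sharp$ and $\nu'^\flat$ in the same way with $\beta$.

\section{Evaluating $\cO(\nu^\sharp,\nu'^\sharp)$}\label{sec:polar}

Let $\hat\rho_i(h,t)=\sum_{a\bmod t}\rho_i(a,t)e(ah/t)$. Write $\alpha'$ for $\alpha$ with $\alpha_i$ deleted, and put $\mathfrak z_i=\prod_{l\ne i}\zeta(1-\alpha_i+\alpha_l)$.

\begin{lem}\label{lem:res}
We have
\begin{equation}\label{rho}
\hat\rho_i(h,t)=t^{2\alpha_i-1}\sum_{n|(h,t)}n^{1-\alpha_i}\sum_{m\ge1}\frac{\cC_{\alpha'}(t/n,nm)}{m^{1-\alpha_i}},
\end{equation}
where the sum over $m$ means $\mathfrak z_iK_{\alpha'}(t/n,n;1-\alpha_i,1)$. Moreover
\begin{equation}\label{rhobound}
\sum_{a\bmod t}|\rho_i(a,t)|^2\ll\Xi^6t^{-1+\epsilon},\qquad\sum_{t\le Q^{101}}\ \sum_{a\bmod t}|\rho_i(a,t)|^2\ll\Xi^B\LL^3 .
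\end{equation}
\end{lem}

\begin{proof}
By analytic continuation in $\alpha$, it suffices to prove \eqref{rho} when $\re\alpha_l>\re\alpha_i$ for all $l\ne i$. We have
\[
\sum_{a\bmod t}G(s;a,t)e(ah/t)=\sum_{cd=t}d^{1-2s}\sum_m\frac{\cC_\alpha(d,m)S(m,h;c)}{m^s}.
\]
Multiplying out \eqref{cauchy} with \eqref{hecke} gives
\[
\cC_\alpha(d,m)=\sum_{g|d}\ \sum_{m_1l=m}\cC_{\alpha'}(d/g,gm_1)(gl)^{-\alpha_i}.
\]
The pole comes from the sum over $l$. The mean value of $S(m_1l,h;c)$ over $l$ is $S(0,h;c)$ if $c\mid m_1$, and is $0$ otherwise. Writing $m_1=cm$ and $n=cg$, we obtain
\[
\hat\rho_i(h,t)=t^{2\alpha_i-1}\sum_{n|t}n^{-\alpha_i}\sum_{c|n}S(0,h;c)\sum_m\frac{\cC_{\alpha'}(t/n,nm)}{m^{1-\alpha_i}} .
\]
The sum over $c$ is $n1_{n|h}$, which proves \eqref{rho}.

By Parseval's identity, $\sum_a|\rho_i(a,t)|^2=|\mathfrak z_i|^2\vartheta(t)/t$, where
\[
\vartheta(t)=\sum_{h\bmod t}\Big|t^{2\alpha_i-1}\sum_{n|(h,t)}n^{1-\alpha_i}K_{\alpha'}(t/n,n;1-\alpha_i,1)\Big|^2
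\]
is multiplicative. From \eqref{Kbound} and $\sum_h(h,t)^2\le t^2\sigma(t)$ we get $\vartheta(t)\ll t^\epsilon$. At a prime,
\[
\vartheta(p)=\Big|\sum_{l\ne i}p^{\alpha_i-\alpha_l}\Big|^2+O(p^{-1/2}).
\]
So $\sum_t\vartheta(t)t^{-1-20/\LL}$ is bounded by a product of nine zeta values. Three are $O(\LL)$ and six are $O(\Xi)$. This proves \eqref{rhobound}.
\end{proof}

We use \eqref{rho} to define $\hat\rho_i$ for more general $\alpha$. It is unchanged when a constant is added to all entries of $\alpha$. Fix $i,j$ and put
\[
H_t(w)=\sum_{h\ge1}\hat\rho_i(h,t)\hat\rho_j'(h,t)h^{-w}.
\]
The coefficients are periodic, so $H_t$ continues to $\mathbb C$ with at most a simple pole at $w=1$.

\begin{lem}\label{lem:swap}
Suppose that $\re\alpha_i,\re\beta_j<1/4$ and that the other six entries have positive real part. Put $w=1-\alpha_i-\beta_j$. Then, away from poles,
\[
\sum_{t\ge1}t^{2w-2}H_t(w)=\cZ_{ij}(\alpha;\beta),
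\]
and the series converges absolutely.
\end{lem}

\begin{proof}
With the evident notation for $\beta$, \eqref{rho} gives
\[
t^{2w-2}H_t(w)=\frac{\mathfrak z_i\mathfrak z_j'\zeta(w)}{t^2}\sum_{n_1,n_2|t}\frac{n_1^{1-\alpha_i}n_2^{1-\beta_j}}{[n_1,n_2]^w}K_{\alpha'}K_{\beta'} .
\]
The fraction inside the sum has modulus at most $[n_1,n_2]\le t$. If the other six entries have real part at least $a_0>0$, then $K_{\alpha'}K_{\beta'}\ll t^{\epsilon-2a_0}$ by \eqref{Kbound}. So the series converges absolutely to a meromorphic function. It now suffices to prove the identity when $\re\alpha_i,\re\beta_j<-1$ and the other real parts exceed $1$.

Let $(U_p)$ be Haar distributed in $\prod_pU(2)$. Define a completely multiplicative $\chi$ by $\chi(p)=\det U_p$, and a multiplicative $\lambda$ by $\lambda(p^l)=\operatorname{tr}\operatorname{Sym}^lU_p$. Put $L(s)=\sum\lambda(n)n^{-s}$ and $\bar L(s)=\sum\bar\lambda(n)n^{-s}$. Then \eqref{hecke} and \eqref{cauchy} hold, $\bar\lambda=\bar\chi\lambda$, and the functions $\chi(d)\lambda(m)$ with $d\in\mathbb Q_{>0}$, $m\ge1$ are orthonormal. Hence $\cZ_{ij}(\alpha;\beta)$ is the mean value of
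\[
\Big[\bar L(\tfrac12-\alpha_i)\prod_{l\ne i}L(\tfrac12+\alpha_l)\Big]\Big[L(\tfrac12-\beta_j)\prod_{l\ne j}\bar L(\tfrac12+\beta_l)\Big].
\]
Expand the first bracket using $\lambda(m)\bar\lambda(l)=\sum_{g|(m,l)}\chi(m/g)\bar\lambda(ml/g^2)$. By \eqref{rho} it equals
\[
\sum_{t,h\ge1}t^{-2\alpha_i}h^{\alpha_i-1/2}\hat\rho_i(h,t)\,\chi(t)\bar\lambda(h).
\]
The second bracket has the corresponding expansion in $\bar\chi(t)\lambda(h)$. Orthonormality gives the lemma.
\end{proof}

We can now evaluate $\cO(\nu^\sharp,\nu'^\sharp)$. Weber's second exponential integral \cite[\S13.31]{Wa} gives
\[
\mathcal K_\pm(x,y;X)=\lim_{\epsilon\to0^+}4\pi^2\int_0^\infty J_{k-1}(4\pi\sqrt{xz})J_{k-1}(4\pi\sqrt{yz})e(\mp Xz)e^{-\epsilon z}\,dz .
\]
Let $F_1(z)=2\pi\int V_1(x)x^{-1/2-\alpha_i}J_{k-1}(4\pi\sqrt{xz})\,dx$, and define $F_2$ likewise from $V_2$ and $\beta_j$. The product $F=F_1F_2$ is smooth and rapidly decreasing on $[0,\infty)$, and vanishes to order at least $2$ at $0$. Extend it by zero, and let $\widehat F(X)=\int F(z)e(-Xz)dz$. The $(i,j)$ term of $\cO(\nu^\sharp,\nu'^\sharp)$ is
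\[
\sum_{t\ge1}\sum_{r\ne0}\mathfrak s(rq,t)\widehat F(rtq),\qquad\mathfrak s(r,t)=\sum_{a\bmod t}\rho_i(a+r,t)\rho_j'(a,t).
\]
If $q\nmid t$, the substitution $a\mapsto qa$ shows that $\mathfrak s(rq,t)=\mathfrak s(r,t)$. By \eqref{rhobound}, $\mathfrak s\ll\Xi^6t^{-1+\epsilon}$. From the definition of $\mathcal K_\pm$,
\[
\widehat F(X)\ll\sqrt{MN}\,|X|^{-1}\min(1,MN/X^2).
\]
So we may also replace $\mathfrak s(rq,t)$ by $\mathfrak s(r,t)$ when $q\mid t$, with total error $O(\Xi^6\sqrt{MN}Q^{-5/2})$. This is acceptable in both \eqref{block1} and \eqref{block2}.

Poisson summation modulo $t$ and Mellin inversion give
\begin{align*}
\sum_{r\in\mathbb Z}\mathfrak s(r,t)\widehat F(rtq)&=\frac1{t^2q}\sum_{h\ge1}\hat\rho_i(h,t)\hat\rho_j'(h,t)F\Big(\frac h{t^2q}\Big)\\
&=\frac1{2\pi i}\int_{(2)}\widetilde F(w)(t^2q)^{w-1}H_t(w)\,dw .
\end{align*}
The residue at $w=1$ is the term $r=0$. So the sum over $r\ne0$ is the same integral on the line $\re(w+\alpha_i+\beta_j)=4/5$. Now $\widetilde F$ is the convolution of $\widetilde F_1$ and $\widetilde F_2$, and the Mellin transform of $J_{k-1}$ gives
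\[
q^{-\alpha_i-s}\widetilde F_1(\tfrac12-\alpha_i-s)=\widetilde V_1(s)\frac{\gamma(-\alpha_i-s)}{\gamma(\alpha_i+s)} .
\]
Write $w=1-\alpha_i-\beta_j-s_1-s_2$ with $\re s_1=\re s_2=1/10$. We sum over $t$ by Lemma \ref{lem:swap}, applied to $\alpha+s_1$ and $\beta+s_2$. The result is exactly the $(i,j)$ term of $\cS_0$. With Lemma \ref{lem:formula}, we have shown that
\begin{equation}\label{reduced}
\cS-\cS_0=\cO(\nu,\nu')-\cO(\nu^\sharp,\nu'^\sharp)+O\big(Q^{-1/2}+\Xi^6\sqrt{MN}Q^{-5/2}\big).
\end{equation}

\section{Bounding $\cO(\nu,\nu')-\cO(\nu^\sharp,\nu'^\sharp)$}

For a measure $\nu$ on $(0,\infty)$, let $\|\nu\|_{M,Y}$ be the norm $\|\cdot\|_Y$ of the image of $W(x/M)\nu$ under $x\mapsto x/M$.

\begin{lem}\label{lem:mean}
Let $1\le T,Y\le Q^{101}$. With all sums taken over $t\le T$ and $a\bmod t$,
\begin{gather*}
\sum\|\nu^\sharp_{a,t}\|_{M,Y}^2\ll\Xi^B\LL^3M,\qquad\sum\|\nu^\flat_{a,t}\|_{M,Y}^2\ll\Xi^B\LL^4(TY)^2,\\
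\sum\|\nu_{a,t}\|_{M,Y}^2\ll\LL^B(T^2Y+M).
\end{gather*}
The same bounds hold for $\nu'$, with $N$ in place of $M$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{rhobound}. For the third, fix $d=(a,t)$ and apply Lemma \ref{lem:norm}(c) with moduli up to $T/d$ and length $M/d^2$. Then sum over $d$ using \eqref{Cbound}.

For the second, \eqref{flat}, Cauchy--Schwarz and Plancherel's theorem give
\[
\|\nu^\flat_{a,t}\|_{M,Y}^2\ll\int|G(\tfrac12+i\xi;a,t)|^2(1+|\xi|/Y)^{-4}d\xi .
\]
By \eqref{Gchar}, \eqref{Kbound} and orthogonality in $a'$,
\[
\sum_{a\bmod t}|G(\tfrac12+i\xi;a,t)|^2\ll\sum_{c^*|t}\Big(\frac t{c^*}\Big)^{1/2}\frac{c^*}{\phi(c^*)}\sumstar_{\psi\bmod c^*}\prod_j|L(\tfrac12+i\xi+\alpha_j,\psi)|^2 .
\]
Apply Lemma \ref{lem:dir} for each value of $t/c^*$ and each range $|\xi|\le2^lY$. Both resulting sums converge.
\end{proof}

Split the sums in $\cO$ into blocks $r\sim R$, $t\sim T$. The blocks with $RT>Q^{100}$ total $O(\Xi^BQ^{-10})$, by $J_{k-1}(x)\ll x^2$ and trivial estimates. For each of the other $O(\LL^2)$ blocks put
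\[
K=\sqrt{M/N}\ge1,\qquad Z=\frac{\sqrt{MN}}{RTQ},\qquad U_1=Z_1+KZ\le2KZ_1 .
\]
After rescaling, the phases $e(\pm x/rtq)$ and $e(\pm y/rtq)$ have frequencies $\asymp KZ$ and $\asymp Z/K$. Separate $x$ and $y$ by Lemma \ref{lem:bessel}, and apply Cauchy--Schwarz and Lemma \ref{lem:norm}(a). The factors $w_1$, $w_2$ and $e(\pm y/rtq)$ can be dropped from the norms. For any two families of measures, the block is therefore
\begin{equation}\label{CS}
\ll\frac{\kappa^2}{RTQZ_1}\sum_\pm\sum_{r\sim R}\Big(\sum_{t\sim T}\sum_{a\bmod t}\Big\|e\Big(\frac{\pm x}{rtq}\Big)\nu_{a,t}\Big\|_{M,Z_1}^2\Big)^{1/2}\Big(\sum_{t\sim T}\sum_{a\bmod t}\|\nu'_{a,t}\|_{N,Z_1}^2\Big)^{1/2}.
\end{equation}
The shift $a\mapsto a+rq$ has disappeared, because the sums over $a$ are complete.

\subsection*{Case 1: a single level}
We use $\|e(\pm x/rtq)\nu\|_{M,Z_1}\ll\|\nu\|_{M,U_1}$ and Lemma \ref{lem:mean}. Up to a factor $\Xi^B$, a block of $\cO(\nu^\flat,\nu'^\flat)$ is
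\[
\ll\frac{\kappa^2}{TQZ_1}\cdot TU_1\cdot TZ_1\,\LL^4\ll\frac{TKZ}Q\LL^4=\frac M{RQ^2}\LL^4 .
\]
The blocks of $\cO(\nu^\flat,\nu'^\sharp)$ and $\cO(\nu^\sharp,\nu'^\flat)$ are
\[
\ll\frac{\kappa^2}{TQZ_1}\big(TU_1\sqrt N+TZ_1\sqrt M\big)\LL^{7/2}\ll\frac{\sqrt M}Q\LL^{7/2}.
\]
Summing over $R$ and $T$ and using \eqref{reduced}, we obtain \eqref{block1}.

\subsection*{Case 2: the average over the level}
We write
\[
\cO(\nu,\nu')-\cO(\nu^\sharp,\nu'^\sharp)=\cO(\nu,\nu'^\flat)+\cO(\nu^\flat,\nu'^\sharp).
\]
The measures do not depend on $q$. So we may average \eqref{CS} over $q$ using Cauchy--Schwarz and Lemma \ref{lem:norm}(b). This gains a factor $\theta^{1/2}$, where
\[
\theta=\frac1Q+\frac{Z_1}{U_1}\le\frac1\kappa\Big(\frac1Q+\frac1K\Big).
\]
By Lemma \ref{lem:mean}, up to a factor $(\Xi\LL)^B$, the average of a block is
\[
\ll\frac{\kappa^2\theta^{1/2}}{TQZ_1}\Big((T^2U_1+M)^{1/2}\,TZ_1+TU_1\sqrt N\Big)\ll\frac{\kappa^2\theta^{1/2}}Q(T^2U_1+M)^{1/2}.
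\]
Since $T\le\sqrt{MN}/(QZ)$, we have $T^2U_1\ll M\sqrt{MN}/(Q\kappa)^2$. The last expression is therefore
\[
\ll\frac{\sqrt M}Q\Big(\frac1Q+\frac1K\Big)^{1/2}\Big(1+\frac{\sqrt{MN}}{Q^2}\Big)^{1/2}.
\]
As $M/K=\sqrt{MN}$, this proves \eqref{block2}. The proofs of Lemma \ref{lem:block} and Proposition \ref{prop:A} are complete.

\section{Bounding the sums in Proposition \ref{prop:B}}

We first insert the square of the root number into Petersson's formula.

\begin{lem}\label{lem:root}
If $q\nmid d_1m$, then
\begin{multline*}
\E\,\overline\omega_f^{\,2}\,\overline{\chi(d_1)\lambda_f(m)}\,\chi(d_2)\lambda_f(n)\\
=\frac{2\pi i^{-k}}q\sum_{c\ge1}\frac{S(m,n;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big)\sum_\pm\pm e\Big(\pm\frac{cd_2\overline{d_1m}}q\Big).
\end{multline*}
\end{lem}

\begin{proof}
By \eqref{fe} and \eqref{hecke}, $\overline\omega_f^{\,2}\lambda_f(n)=-q^{-1}\mathfrak g(\bar\chi)^2\lambda_f(q^2n)$. Apply Lemma \ref{lem:pet} to the pair $(q^2n,m)$. There is no diagonal term, and
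\[
\sumstar_{x\bmod cq}\chi(x)e\Big(\frac{mx+q^2n\bar x}{cq}\Big)=\mathfrak g(\chi)\bar\chi(m)\chi(c)S(m,n;c).
\]
For $q\nmid c$ this is the Chinese remainder theorem. For $q\mid c$ the substitution $x\mapsto x+c$ multiplies the left side by $e(m/q)\ne1$, so both sides vanish. Finally, $\mathfrak g(\chi)\mathfrak g(\bar\chi)=-q$, and the mean of $\mathfrak g(\bar\chi)\chi(y)$ over odd $\chi$ is $e(y/q)-e(-y/q)$.
\end{proof}

Insert Lemma \ref{lem:root} into the left side of Proposition \ref{prop:B}. The terms $c>Q^{100}$ are trivially negligible. Fix $d_1,d_2$, the sign, and a range $c\sim C$, and put
\[
M_1=M/d_1^2\ge\tfrac12,\qquad N_1=N/d_2^2\ge\tfrac12,\qquad Z=\sqrt{M_1N_1}/C .
\]
We remove the absolute values by coefficients $|\theta_q|\le1$, which also absorb the factor $Q/q$. By Cauchy--Schwarz in $(c,m)$, this piece is
\begin{equation}\label{piece}
\ll\frac{\sigma(d_1)^A\sigma(d_2)^A}{d_1d_2}\cdot\frac{(\Sigma_1\Sigma_2)^{1/2}}{Q^2}.
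\end{equation}
Here, for some $|b_n|\le\sigma(n)^A/\sqrt n$,
\begin{align*}
\Sigma_1&=\sum_{m\sim M_1}\sigma(m)^{2A}\sum_{c\sim C}\Big|\sum_{q\nmid d_1m}\theta_q\,e\Big(\pm\frac{cd_2\overline{d_1m}}q\Big)\Big|^2,\\
\Sigma_2&=\frac1{C^2M_1}\sum_{c\sim C}\sum_{m\sim M_1}\Big|\sum_{n\sim N_1}b_nS(m,n;c)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big)\Big|^2 .
\end{align*}
In $\Sigma_1$ we have $d_1m\le2M/d_1$ and $cd_2\le2\sqrt{MN}/(d_1\kappa)$. Lemma \ref{lem:frac} gives
\[
\Sigma_1\ll\frac{\LL^BQ}{d_1\kappa}\big(M\sqrt{MN}+Q\sqrt{MN}+QM\big).
\]
In $\Sigma_2$ we separate variables by Lemma \ref{lem:bessel} and apply Cauchy--Schwarz in $\xi$. We then extend the sum over $m$ to $O(1+M_1/C)$ complete residue systems modulo $c$, and use
\[
\sum_{m\bmod c}\Big|\sum_nb_nn^{i\xi}S(m,n;c)\Big|^2=c\sumstar_{a\bmod c}\Big|\sum_nb_nn^{i\xi}e\Big(\frac{an}c\Big)\Big|^2 .
\]
Parts (a) and (c) of Lemma \ref{lem:norm} now give
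\[
\Sigma_2\ll\LL^B\kappa^4\Big(1+\frac C{M_1}\Big)\Big(1+\frac{N_1}{C^2Z_1}\Big).
\]
Let $K_1=\sqrt{N_1/M_1}\le d_1\sqrt{N/M}$. Then $C/M_1=K_1/Z$ and $N_1/(C^2Z_1)\le K_1/C$, and the product of these two is at most $K_1/M_1\le2K_1$. Hence $\Sigma_2\ll\LL^B\kappa^3d_1(1+\sqrt{N/M})$, and
\[
\Sigma_1\Sigma_2\ll\LL^BQ\big(M^{3/2}N^{1/2}+MN+Q(M+N)\big).
\]
We insert this in \eqref{piece}. The sums over $d_1$, $d_2$ and $C$ cost a further power of $\LL$. This proves Proposition \ref{prop:B}, and with it Theorem \ref{main}.

\end{document}
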